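\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MI}{\mathsf{MI}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cutoff and the Limit Profile of the Interchange Process\\ via Contraction of $\Phi$-Mutual Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

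\begin{abstract}
The interchange process shuffles $n$ cards placed on the vertices of a graph by swapping the two cards on each edge at random times. It has long been expected to exhibit cutoff on tori, grids and the hypercube. We prove cutoff on every sequence of weighted graphs on which the log-Sobolev constant of a single card is comparable to its spectral gap $\lambda$. This includes tori and grids of every side length and dimension, and the hypercube. The mixing time is $(1+o(1))\frac{\log n}{2\lambda}$, the window is $O(1/\lambda)$, and the limit profile is Gaussian. More precisely, inside the window the deck is asymptotically distributed as $n$ independent random walks conditioned to end at distinct vertices. This determines the limit of the $\Phi$-mutual information between the initial and the current deck for every $\Phi$ of at most quadratic growth. To control the information shared among many cards, we deal the cards one at a time and show that the reference distributions along this trajectory inherit a Sobolev inequality. To control the information shared among few cards, we compare the deck with independent walks using the octopus inequality.
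\end{abstract}

\noindent\textbf{Keywords:} interchange process, cutoff, limit profile, $\Phi$-mutual information, log-Sobolev inequality, strong data processing inequality

\section{Introduction}

Put a different card on each of the $n$ vertices of a graph, and swap the cards at the ends of each edge at the rings of an independent Poisson clock. This Markov chain on permutations is the \emph{interchange process}. Each card on its own performs a random walk on the graph. The basic question is how much the behavior of one card determines about the mixing of the whole deck.

For the spectral gap the answer is known: the deck and a single card have the same gap $\lambda$~\citep{CLR}. The mixing time is less well understood. A sequence of chains has \emph{cutoff} if its total variation distance to equilibrium falls from near $1$ to near $0$ over a period negligible compared with the mixing time. Cutoff holds for the interchange process on the complete graph~\citep{DSh} and on the path~\citep{Lacoin1}. Whether it holds on general connected graphs is the first open question recorded at the 2004 AIM workshop on mixing times, from a lecture of Diaconis~\citep{AIM}.

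The standard test cases are grids, tori and the hypercube. Wilson~\citep{Wilson} proved the lower bound $(1-o(1))\frac{\log n}{2\lambda}$ for grids and the hypercube. Upper bounds of the same order, with unspecified constants, are due to Alon and Kozma~\citep{AK} for tori of fixed dimension and to Hermon and Salez~\citep{HS} for the hypercube. Recently Hermon, Kozma and Salez~\citep{HKS} proved cutoff on a large class of graphs for the \emph{exclusion process}, in which the cards carry only two colors. That process is a projection of the interchange process, so its mixing does not imply that the deck has mixed. To our knowledge, cutoff for the deck has remained open on tori, on grids of dimension at least two, and on the hypercube. Appendix~\ref{app:related} discusses further related work.

We study the problem through the $\Phi$-mutual information between the initial deck and the deck at time $t$. For a suitable $\Phi$, this is exactly the total variation distance to equilibrium.

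\paragraph{Contributions.}
We assume only that the log-Sobolev constant of one card is comparable to $\lambda$. We identify the law of the deck inside the cutoff window up to a vanishing $L^2$ error, and deduce the limit of the $\Phi$-mutual information (Theorem~\ref{thm:main}). This gives cutoff with window $O(1/\lambda)$ (Corollary~\ref{cor:cutoff}). For tori, grids and the hypercube it gives the location and the profile explicitly (Corollary~\ref{cor:grids}), and shows that Wilson's lower bound is sharp. The two main ingredients are a sharp bound on the chi-squared mutual information (Theorem~\ref{thm:chi}) and a strong data processing inequality for the deck (Theorem~\ref{thm:sdpi}).

\subsection{Sobolev Inequalities along a Trajectory}

One step of our proof resembles an idea of Liang, Mitra and Wibisono~\citep{LMW}, developed for Langevin samplers. They bound the information that a chain retains about its initial state by accumulating strong data processing inequalities. The reference distribution changes at every step, so their main task is to show that each reference distribution along the trajectory inherits a Sobolev inequality.

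We consider the trajectory obtained by dealing the cards in a random order. At each step the reference distribution is uniform on the vertices that are still vacant. The subgraph induced on these vertices may be disconnected, and then it satisfies no Sobolev inequality. We therefore first replace the swap rates by the heat kernel of one card, which the octopus inequality allows with no loss in the constant. For the new rates, the vacant sets do inherit a Sobolev inequality, with a small additive defect. Summing over the trajectory gives a strong data processing inequality for the whole deck.

This inequality removes the information carried jointly by a positive fraction of the cards. The remaining information involves few cards, and these rarely meet under the new rates. A spectral comparison with independent walks then gives the exact constants.

\section{Preliminaries}\label{sec:prelim}

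Let $V$ be a set of $n$ vertices with symmetric rates $c_{xy}\ge0$ whose support is a connected graph. Inner products and the norm $\|\cdot\|$ refer to counting measure. We write
\[
L=\log n,\qquad \ell=\log\log n .
\]

\subsection{The Random Walk of One Card}

The Laplacian $\Delta g(x)=\sum_y c_{xy}(g(x)-g(y))$ has eigenvalues $0=\lambda_0<\lambda=\lambda_1\le\dots\le\lambda_{n-1}$ and orthonormal eigenvectors $\varphi_j$. The heat kernel is $p_t=e^{-t\Delta}$. The location of the cutoff will be determined by
\[
v(t)=n\sum_{j\ge1}e^{-2\lambda_jt}.
\]

\begin{definition}
The log-Sobolev constant is the largest $\alpha$ such that $\alpha\sum_x g(x)^2\log(n\,g(x)^2)\le\ip{g}{\Delta g}$ whenever $\|g\|=1$.
\end{definition}

\begin{assumption}\label{ass}
We consider a sequence of weighted graphs with $n\to\infty$ and $\alpha\ge\lambda/K$ for a constant $K$.
\end{assumption}

Assumption~\ref{ass} holds if $\max_x np_{1/\lambda}(x,x)$ is bounded, and it is preserved, with the same $K$, by Cartesian products of any number of factors~\citep[Corollary~3.11 and Lemma~3.2]{DSC96}. It is invariant under rescaling time. \emph{In all lemmas and proofs we rescale so that $\lambda=1$.} ``Large $n$'' and asymptotic notation may depend on $K$ and on the sequence of times under consideration.

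\begin{lemma}\label{lem:one}
Under Assumption~\ref{ass}, the following hold for large $n$.
\begin{itemize}
\item[(a)] If $g$ is supported on at most $\rho n$ vertices, where $\rho\le1$, then $\ip{g}{p_sg}\le\rho^{\tanh(s/K)}\|g\|^2$. In particular, $p_s(x,y)\le n^{-\tanh(s/K)}$.
\item[(b)] For $s\ge K\ell$ and $b\ge1$,
\[
\sum_{j:\lambda_j\ge b}e^{-s\lambda_j}\le e^{-b(s-K\ell)},\qquad |np_s(x,y)-1|\le e^{-(s-K\ell)}.
\]
At most $L^{3K}$ indices $j\ge1$ have $\lambda_j\le3$, and each of them has $\max_x\varphi_j(x)^2\le L^{3K}/n$.
\item[(c)] If $v(t_n)\to v\in(0,\infty)$, then $2t_n=L+O(\ell)$ and $n\sum_{j\ge1:\lambda_j\le3}e^{-2\lambda_jt_n}\to v$.
\end{itemize}
\end{lemma}

\subsection{The Interchange Process}

We name each card by a vertex and let $\sigma(x)$ be the position of card $x$. For a pair $e=\{x,y\}$, the transposition $\tau_e$ acts on decks by $\sigma\mapsto\tau_e\sigma$. It also acts on tuples in $V^k$, coordinate by coordinate. For a symmetric nonnegative matrix $W$, set
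\[
H[W]=\sum_{e=\{x,y\},\,x\ne y}W(x,y)\,(I-\tau_e),\qquad H=H[c].
\]
The interchange process $(\sigma_t)$ has generator $-H$, and its stationary law $\pi$ is uniform. Let $\mu_t$ be the law of $\sigma_t$ started from the identity, and let $h_t=\mu_t/\pi$.

The next lemma holds on functions of decks, and hence in every orthogonal representation of the symmetric group. It is the doubling argument of Alon and Kozma~\citep{AK}, carried out without loss.

\begin{lemma}\label{lem:smooth}
For every $s>0$, we have $H[p_s]\preceq sH$.
\end{lemma}

We prove Lemmas~\ref{lem:one} and~\ref{lem:smooth} in Appendix~\ref{app:prelim}.

\subsection{$\Phi$-Mutual Information}

\begin{definition}
Let $\Phi\colon[0,\infty)\to\R$ be continuous and convex with $\Phi(1)=0$. Let $\sigma_0\sim\pi$, and let $\rho_t$ be the joint law of $(\sigma_0,\sigma_t)$. The $\Phi$-mutual information is $\MI_\Phi(\sigma_0;\sigma_t)=\E_{\pi\otimes\pi}\,\Phi\big(\rho_t/(\pi\otimes\pi)\big)$.
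\end{definition}

Renaming the cards is a symmetry of the process, so $\MI_\Phi(\sigma_0;\sigma_t)=\E_\pi\Phi(h_t)$. The choice $\Phi(r)=|r-1|/2$ gives the total variation distance $d(t)$ to equilibrium from any initial deck. We write $\tmix(\epsilon)=\inf\{t:d(t)\le\epsilon\}$. The choice $\Phi(r)=(r-1)^2$ gives $\E_\pi h_t^2-1$. We will use the R\'enyi form of this quantity,
\begin{equation}\label{eq:I2}
I_2(t)=\log\E_\pi h_t^2=\log\big(n!\,\mu_{2t}(\mathrm{id})\big)=\log\tr e^{-2tH},
\end{equation}
where the trace is over functions of decks.

\section{Limit of $\Phi$-Mutual Information along the Interchange Process}

Run $n$ independent walks, one from each vertex, and condition them to be at distinct vertices at time $t$. The resulting permutation has density proportional to
\[
F_t(\sigma)=\prod_{x\in V}np_t(x,\sigma(x)).
\]
Our main result says that the deck has asymptotically the same law.

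\begin{theorem}\label{thm:main}
Suppose Assumption~\ref{ass} holds and $v(t_n)\to v\in(0,\infty)$. Then $\E_\pi(h_{t_n}-F_{t_n})^2\to0$. Moreover, if $\Phi(r)=O(r^2)$ as $r\to\infty$, then
\[
\MI_\Phi(\sigma_0;\sigma_{t_n})\longrightarrow\E\,\Phi\big(e^{\sqrt v\,\xi-v/2}\big),\qquad \xi\sim\mathcal N(0,1).
\]
In particular, $d(t_n)\to\erf(\sqrt{v/8})$, the Shannon mutual information tends to $v/2$, and the chi-squared mutual information tends to $e^v-1$.
\end{theorem}

\begin{corollary}\label{cor:cutoff}
Under Assumption~\ref{ass}, the interchange process has cutoff. If $t_*$ is defined by $v(t_*)=1$, then for each fixed $\epsilon\in(0,1)$,
\[
\tmix(\epsilon)=t_*+O_\epsilon(1/\lambda),\qquad t_*=\frac{\log n+O(\log\log n)}{2\lambda}.
\]
\end{corollary}

\begin{corollary}\label{cor:grids}
Give every edge rate $1$, and let $m$ and $q$ vary in any way such that $n=m^q\to\infty$. Consider either
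\begin{itemize}
\item the torus $(\mathbb Z/m\mathbb Z)^q$ with $m\ge3$, for which $\lambda=2-2\cos(2\pi/m)$ and we set $M=2q$; or
\item the grid $\{1,\dots,m\}^q$ with $m\ge2$, for which $\lambda=2-2\cos(\pi/m)$ and we set $M=q$.
\end{itemize}
Then for every fixed $u\in\R$,
\[
d\Big(\frac{\log(Mn)+u}{2\lambda}\Big)\longrightarrow\erf\Big(\frac{e^{-u/2}}{\sqrt8}\Big).
\]
In particular, on the hypercube $\{0,1\}^q$ we have $\tmix(\epsilon)=\frac{q\log2+\log q}{4}+O_\epsilon(1)$.
\end{corollary}

Some hypothesis on the graph is necessary. On the complete graph the profile is Poisson and not Gaussian~\citep{Teyssier}. If one vertex is attached by a sufficiently slow edge to a complete graph, the deck mixes when that edge first rings, and there is no cutoff. In both examples $\lambda/\alpha$ is of order $\log n$.

\subsection{Proof Sketch of Theorem~\ref{thm:main}}

We expand $\E_\pi(h_t-F_t)^2=\E_\pi h_t^2-2\E_{\mu_t}F_t+\E_\pi F_t^2$ and estimate each term. The last term involves only a uniform permutation.

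\begin{lemma}\label{lem:F}
In the setting of Theorem~\ref{thm:main}, $F_{t_n}$ converges in distribution under $\pi$ to $e^{\sqrt v\,\xi-v/2}$, and $\E_\pi F_{t_n}^3$ is bounded. Consequently $\E_\pi F_{t_n}^2\to e^v$.
\end{lemma}

For the middle term we need only a lower bound, which follows from Jensen's inequality.

\begin{lemma}\label{lem:cross}
In the setting of Theorem~\ref{thm:main}, $\liminf\E_{\mu_{t_n}}F_{t_n}\ge e^v$.
\end{lemma}

The first term is the difficult one, and it is the subject of the next two sections. The full proofs of Theorem~\ref{thm:main}, both lemmas and both corollaries are in Appendix~\ref{app:main}.

\section{Convergence of Chi-Squared Mutual Information}

\begin{theorem}\label{thm:chi}
Suppose Assumption~\ref{ass} holds and $v(t_n)\to v\in(0,\infty)$. Then $\limsup\E_\pi h_{t_n}^2\le e^v$.
\end{theorem}

\subsection{Proof Sketch of Theorem~\ref{thm:chi}}

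We split the trace in~\eqref{eq:I2} according to the number of cards involved. Let $\cV_k$ be the span of the functions that depend on the positions of at most $k$ cards. Let $Z_k(T)$ be the trace of $e^{-TH}$ on $\cV_k\ominus\cV_{k-1}$, with $Z_0=1$. Then $\E_\pi h_t^2=\sum_kZ_k(2t)$.

Let $\cH_k$ be the space of functions on $V^k$ that vanish on tuples with a repeated entry and sum to zero in each coordinate. For an operator $A$ on $\R^V$, write $A_i$ for its action on the $i$-th coordinate. The first lemma turns a comparison with independent walks into a bound on $Z_k$.

\begin{lemma}\label{lem:degree}
Let $\psi$ be a real function and $\eta\ge0$. Suppose $\ip{g}{Hg}\ge\sum_i\ip{g}{\psi(\Delta)_i\,g}-k\eta\|g\|^2$ for all $g\in\cH_k$. Then
\[
Z_k(T)\le\binom nk\Big(e^{\eta T}\sum_{j\ge1}e^{-\psi(\lambda_j)T}\Big)^k.
\]
\end{lemma}

We have two such comparisons. Both use $f_s(x)=(1-e^{-sx})/s$, which is increasing and satisfies $f_s(x)\ge x-sx^2/2$. The operator $f_s(\Delta)$ is the Laplacian of the rates $p_s/s$.

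\begin{lemma}\label{lem:A}
Under Assumption~\ref{ass}, for all $s>0$ and $g\in\cH_k$,
\[
\ip{g}{Hg}\ge\sum_i\ip{g}{f_s(\Delta)_i\,g}-\frac ks\Big(\frac kn\Big)^{\tanh(s/K)}\|g\|^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:B}
Let $\Pi$ be a spectral projection of $\Delta$, and let $\delta=\max_x\Pi(x,x)$. For all $r>0$ and $g\colon V^k\to\R$,
\[
\ip{g}{Hg}\ge\sum_i\ip{g}{(f_r(\Delta)\Pi)_i\,g}-\frac{5k^2\sqrt\delta}{r}\|g\|^2 .
\]
\end{lemma}

Lemma~\ref{lem:A} controls all frequencies but slightly slows the low ones. Lemma~\ref{lem:B} is very accurate at low frequencies and ignores the others. For $k\le n^{1/10}$, a convex combination of the two gives $Z_k\le(v+o(1))^k/k!$. For larger $k$ up to a small multiple of $n$, Lemma~\ref{lem:A} alone shows that $Z_k$ is negligible. Beyond that the cards are too crowded to behave independently, and we use Theorem~\ref{thm:sdpi} below. Appendix~\ref{app:chi} contains the full proof.

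\section{Contraction of R\'enyi Mutual Information}

The following is a strong data processing inequality with an additive defect. The defect is small compared with the initial information $I_2(0)=\log n!$.

\begin{theorem}\label{thm:sdpi}
Suppose Assumption~\ref{ass} holds, and let $D=2nL/\ell^2$. For large $n$ and all $0\le s\le t$,
\[
I_2(t)-D\le\exp\Big(-\frac{\lambda\ell^2}{8L}(t-s)\Big)\,\big(I_2(s)-D\big).
\]
\end{theorem}

\subsection{Proof Sketch of Theorem~\ref{thm:sdpi}}

Let $W=p_{\ell^{-4}}$. Call $U\subseteq V$ \emph{spread} if $\sum_{y\in U}W(x,y)\ge\ell^{-2}/2$ for all $x\in V$. Write $\pi_U$ for the uniform law on $U$, and
\[
\cD_U(g)=\frac12\sum_{x,y\in U}W(x,y)\,(g(x)-g(y))^2 .
\]
The next lemma says that the reference distributions along the dealing trajectory inherit a Sobolev inequality.

\begin{lemma}\label{lem:vacant}
Under Assumption~\ref{ass}, the following hold for large $n$.
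\begin{itemize}
\item[(a)] A uniformly random set of any fixed size at least $n/\ell^2$ is spread with probability at least $1-n^{-2}$.
\item[(b)] If $U$ is spread, every probability distribution $\nu$ on $U$ satisfies
\[
\KL(\nu\,\|\,\pi_U)\le16\,\ell^2L\;\cD_U(\sqrt\nu)+2\ell^5 .
\]
\end{itemize}
\end{lemma}

The chain rule splits the relative entropy of the deck among the steps of the trajectory. Each swap is charged to the one of its two cards that is dealt first, so the Dirichlet form splits as well.

\begin{lemma}\label{lem:deck}
Under Assumption~\ref{ass}, for large $n$, every probability distribution $\mu$ on decks satisfies
\[
\KL(\mu\,\|\,\pi)\le\frac{16L}{\ell^2}\ip{\sqrt\mu}{H\sqrt\mu}+D .
\]
\end{lemma}

Theorem~\ref{thm:sdpi} follows by differentiating $I_2$ in time. The proofs are in Appendix~\ref{app:sdpi}.

\section{Discussion}

We have shown that when $\alpha\asymp\lambda$, the spectrum of one card determines the cutoff time and the limit profile of the whole deck. This settles the cutoff question for tori, grids and the hypercube. It does not settle it for all graphs.

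Two extensions seem natural. The first is to weaken Assumption~\ref{ass} to $\lambda/\alpha=o(\log n)$, which would be optimal by the examples after Corollary~\ref{cor:grids}. The main obstacle is the defect $D$, which would have to be much smaller. The second is to treat bounded-degree expanders. There the smoothing that separates the cards also changes the relevant eigenvalues by a constant factor, so our comparison does not give a sharp constant.

\appendix

\section{Additional Related Works}\label{app:related}

Upper bounds for the interchange process have mostly come from comparison with the complete graph, first by canonical paths~\citep{DSC93} and later by the octopus inequality~\citep{AK,HS}. These comparisons lose constant factors. Lacoin's proof of cutoff on the path~\citep{Lacoin1} uses a monotonicity that is specific to the path. For the exclusion process, general bounds were proved in~\citep{Oliveira,HP}, a Gaussian profile on the cycle in~\citep{Lacoin2}, and cutoff on a broad class of graphs in~\citep{HKS}. Pedrotti and Salez~\citep{PS} showed that a Poincar\'e inequality along the time evolution of any Markov process bounds its mixing window, an idea closely related to that of~\citep{LMW}.

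Several of our tools have precedents. Lemma~\ref{lem:smooth} sharpens the argument of~\citep{AK}. Revealing one coordinate at a time to prove a log-Sobolev inequality goes back to the martingale method; see Lee and Yau~\citep{LY}. Treating a dilute set of cards as independent is analogous to the spin-wave approximation for the Heisenberg ferromagnet; see~\citep{CGS}. Identifying a likelihood ratio by matching second moments follows the pattern of small subgraph conditioning~\citep{Janson}.

\section{Proofs for the Preliminaries}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:one}}

\textbf{Part (a).} Let $|\cdot|_q$ denote the $L^q$ norm for the uniform probability measure on $V$. Hypercontractivity~\citep[Theorem~3.5]{DSC96} and duality give $|p_{s/2}g|_2\le|g|_q$ for $q=1+e^{-2s/K}$. By H\"older's inequality, $|g|_q^2\le\rho^{2/q-1}|g|_2^2$, and $2/q-1=\tanh(s/K)$. This proves the first claim. Taking $g=1_x$ bounds $p_s(x,x)$, and $p_s(x,y)^2\le p_s(x,x)p_s(y,y)$.

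\textbf{Part (b).} Since $1-\tanh\ell\le2/L^2$, part (a) gives $np_{K\ell}(x,x)\le e^{2/L}\le2$. Equivalently,
\[
\sum_{j\ge1}e^{-K\ell\lambda_j}\varphi_j(x)^2\le\frac1n\qquad\text{for all }x.
\]
This gives the bound on $\varphi_j(x)^2$. Together with Cauchy--Schwarz and $\lambda_j\ge1$, it gives the bound on $|np_s-1|$. Summing over $x$ yields $\sum_{j\ge1}e^{-K\ell\lambda_j}\le1$, which gives the other two claims.

\textbf{Part (c).} From $v(t_n)\ge ne^{-2t_n}$ we get $2t_n\ge L-O(1)$. Then (b) with $b=1$ gives $2t_n\le L+K\ell+O(1)$. By (b) with $b=3$, the eigenvalues above $3$ contribute $o(1)$ to $v(t_n)$. \qed

\subsection{Proof of Lemma~\ref{lem:smooth}}

The octopus inequality~\citep[Theorem~2.3]{CLR} states that for any vertex $z$ and nonnegative weights $(w_x)_{x\ne z}$,
\[
\Big(\sum_{x\ne z}w_x\Big)\sum_{x\ne z}w_x(I-\tau_{zx})\succeq\sum_{\{x,y\}\not\ni z}w_xw_y(I-\tau_{xy}).
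\]
Let $W$ be symmetric and stochastic. Apply this with $w_x=W(z,x)$ and sum over $z$. The coefficient of $I-\tau_{xy}$ becomes $W(x,y)(2-W(x,x)-W(y,y))$ on the left and $\sum_{z\ne x,y}W(x,z)W(z,y)$ on the right. Adding $W(x,y)(W(x,x)+W(y,y))$ to both coefficients gives $2H[W]\succeq H[W^2]$.

Now take $W=I-2^{-m}s\Delta$, which is stochastic for large $m$. Iterating gives $H[W^{2^m}]\preceq2^mH[W]=sH$. Finally, $W^{2^m}\to p_s$ as $m\to\infty$. \qed

\section{Proofs for the R\'enyi Mutual Information}\label{app:sdpi}

\subsection{Proof of Lemma~\ref{lem:vacant}}

Let $\epsilon=\ell^{-2}$. For large $n$, we have $\tanh(\ell^{-4}/K)\ge1/(2K\ell^4)$.

\textbf{Part (a).} By Lemma~\ref{lem:one}(a), all entries of $W$ are at most $w=\exp(-L/(2K\ell^4))$. For fixed $x$, the sum $\sum_{y\in U}W(x,y)$ has mean $|U|/n\ge\epsilon$. The Chernoff bound applies to sampling without replacement~\citep[Theorem~4]{Hoeffding63}. So this sum is below $\epsilon/2$ with probability at most $e^{-\epsilon/(8w)}$. Since $1/w$ grows faster than every power of $L$, this is at most $n^{-3}$. Take a union bound over $x$.

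\textbf{Part (b).} Let $\rho=e^{-\ell^5}$ and $g=(\sqrt\nu-(\rho n)^{-1/2})_+$, extended by zero outside $U$. The support of $g$ has at most $\rho n$ points. Lemma~\ref{lem:one}(a) therefore gives
\[
\ip{g}{Wg}\le e^{-\ell/(2K)}\|g\|^2\le\frac\epsilon4\|g\|^2 .
\]
Truncation decreases $\cD_U$, and $U$ is spread, so
\[
\cD_U(\sqrt\nu)\ge\cD_U(g)=\sum_{x\in U}g(x)^2\sum_{y\in U}W(x,y)-\ip{g}{Wg}\ge\frac\epsilon4\|g\|^2 .
\]
Let $A=\{x:\nu(x)>4/(\rho n)\}$. On $A$ we have $\nu\le4g^2$. Hence
\[
\KL(\nu\,\|\,\pi_U)\le\sum_x\nu(x)\log(n\nu(x))\le\log\frac4\rho+L\,\nu(A)\le2\ell^5+\frac{16L}{\epsilon}\cD_U(\sqrt\nu). \qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:deck}}

Fix an order $a_1,\dots,a_n$ of the cards, and let $\sigma\sim\mu$. Let $\omega_i=(\sigma(a_1),\dots,\sigma(a_{i-1}))$. Let $U_i$ be the set of vertices not in $\omega_i$, and let $\nu_i$ be the conditional law of $\sigma(a_i)$ given $\omega_i$. The chain rule gives
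\begin{equation}\label{eq:chain}
\KL(\mu\,\|\,\pi)=\sum_i\E\,\KL(\nu_i\,\|\,\pi_{U_i}).
\end{equation}

Next we split the Dirichlet form. Charging each swap to its earlier card gives
\[
\ip{\sqrt\mu}{H[W]\sqrt\mu}=\frac12\sum_i\sum_{\omega}\ \sum_{x\ne y\notin\omega}W(x,y)\sum_{\sigma:\ \omega_i=\omega,\ \sigma(a_i)=x}\Big(\sqrt{\mu(\sigma)}-\sqrt{\mu(\tau_{xy}\sigma)}\Big)^2,
\]
where $(x,y)$ runs over ordered pairs. The map $\sigma\mapsto\tau_{xy}\sigma$ is a bijection from $\{\omega_i=\omega,\ \sigma(a_i)=x\}$ onto $\{\omega_i=\omega,\ \sigma(a_i)=y\}$. By the triangle inequality in $\ell^2$, the innermost sum is at least $\mu(\omega_i=\omega)\,(\sqrt{\nu_i(x)}-\sqrt{\nu_i(y)})^2$. Together with Lemma~\ref{lem:smooth}, this gives
\begin{equation}\label{eq:split}
\sum_i\E\,\cD_{U_i}(\sqrt{\nu_i})\le\ip{\sqrt\mu}{H[W]\sqrt\mu}\le\ell^{-4}\ip{\sqrt\mu}{H\sqrt\mu}.
\end{equation}

Now average~\eqref{eq:chain} and~\eqref{eq:split} over a uniformly random order, independent of $\sigma$. Whatever $\mu$ is, $U_i$ is then a uniformly random set of size $n-i+1$. By Lemma~\ref{lem:vacant}(a), the expected number of indices $i$ for which $U_i$ is not spread is at most $n/\ell^2+1$. For these indices we use $\KL(\nu_i\,\|\,\pi_{U_i})\le L$. For the others we use Lemma~\ref{lem:vacant}(b). We obtain
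\[
\KL(\mu\,\|\,\pi)\le\frac{16L}{\ell^2}\ip{\sqrt\mu}{H\sqrt\mu}+2n\ell^5+\Big(\frac n{\ell^2}+1\Big)L .
\]
The last two terms sum to at most $D$ for large $n$. \qed

\subsection{Proof of Theorem~\ref{thm:sdpi}}

For $t>0$, consider the probability distribution $\tilde\mu=\mu_t^2/\|\mu_t\|^2$. Its density with respect to $\pi$ is $h_t^2e^{-I_2(t)}$. Jensen's inequality gives $\E_{\tilde\mu}\log h_t\ge-\log\E_{\tilde\mu}[1/h_t]=I_2(t)$. Therefore
\[
\KL(\tilde\mu\,\|\,\pi)=2\,\E_{\tilde\mu}\log h_t-I_2(t)\ge I_2(t).
\]
Since $\partial_t\mu_t=-H\mu_t$, Lemma~\ref{lem:deck} yields
\[
I_2'(t)=-2\ip{\sqrt{\tilde\mu}}{H\sqrt{\tilde\mu}}\le-\frac{\ell^2}{8L}\big(I_2(t)-D\big).
\]
Integrating from $s$ to $t$ proves the theorem. \qed

\section{Proofs for the Chi-Squared Mutual Information}\label{app:chi}

\subsection{Proof of Lemma~\ref{lem:degree}}

Among functions on tuples with distinct entries, $\cH_k$ is the orthogonal complement of the span of the functions that ignore one coordinate. It is invariant under $H$.

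For each set of $k$ cards, fix an ordering $x_1,\dots,x_k$ and send $g$ to the function $\sigma\mapsto g(\sigma(x_1),\dots,\sigma(x_k))$. These $\binom nk$ maps commute with $H$, and their images span $\cV_k$. They send functions that ignore a coordinate into $\cV_{k-1}$. Thus $\cV_k/\cV_{k-1}$ is a quotient of $\binom nk$ copies of $\cH_k$, and
\[
Z_k(T)\le\binom nk\tr_{\cH_k}e^{-TH}.
\]

The space $\cH_k$ is contained in $(\varphi_0^\perp)^{\otimes k}$. On the latter space, $\sum_i\psi(\Delta)_i$ has eigenvalues $\sum_i\psi(\lambda_{j_i})$, indexed by $\bj\in\{1,\dots,n-1\}^k$. By the min-max principle, the $m$-th smallest eigenvalue of $H$ on $\cH_k$ is at least the $m$-th smallest of these numbers minus $k\eta$. Summing over $m$ proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:A}}

Let $W=p_s$. The form $\sum_i\ip{g}{(I-W)_i\,g}$ is the Dirichlet form of $k$ independent walks on $V^k$. Its moves between two tuples with distinct entries also occur, with the same rates, in the Dirichlet form $\ip{g}{H[W]g}$. Since $g$ vanishes on all other tuples, the remaining moves contribute exactly
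\[
\sum_{\bx}g(\bx)^2\sum_{i\ne j}W(x_i,x_j).
\]
Let $S=\{x_1,\dots,x_k\}$. By Lemma~\ref{lem:one}(a), the inner sum is at most $\ip{1_S}{W1_S}\le k(k/n)^{\tanh(s/K)}$. Therefore
\[
\ip{g}{H[W]g}\ge\sum_i\ip{g}{(I-W)_i\,g}-k(k/n)^{\tanh(s/K)}\|g\|^2 .
\]
Divide by $s$ and apply Lemma~\ref{lem:smooth}. \qed

\subsection{Proof of Lemma~\ref{lem:B}}

For $e=\{x,y\}$, let $q_e$ be the orthogonal projection of $\R^V$ onto the span of $1_x-1_y$. On $\R^V$ we have $\tau_e=I-2q_e$. So on functions on $V^k$, the operator $O_e=(I-\tau_e)/2$ projects onto the subspace where an odd number of the commuting projections $q_{e,1},\dots,q_{e,k}$ equal $1$. In particular,
\begin{equation}\label{eq:upper}
O_e\preceq\sum_iq_{e,i},\qquad\text{and hence}\qquad H\preceq\sum_i\Delta_i .
\end{equation}
Let $O_{e,i}$ be the analogous projection for the coordinates other than $i$. Then $O_eq_{e,i}=q_{e,i}(I-O_{e,i})$ and $O_{e,i}\preceq\sum_{j\ne i}q_{e,j}$. Also, the operator norm of $q_e\Pi$ is at most $\sqrt{\Pi(x,x)+\Pi(y,y)}\le\sqrt{2\delta}$.

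Put $B_e=\sum_i(q_e\Pi)_i$. From $\|O_eg-B_eg\|^2\ge0$ we get
\begin{equation}\label{eq:lin}
\ip{g}{O_eg}\ge2\ip{O_eg}{B_eg}-\|B_eg\|^2 .
\end{equation}
Operators on different coordinates commute, so
\begin{align*}
\ip{O_eg}{B_eg}&=\sum_i\ip{g}{(q_e\Pi)_i\,g}-\sum_i\ip{O_{e,i}g}{(q_e\Pi)_i\,O_{e,i}g}\\
&\ge\sum_i\ip{g}{(q_e\Pi)_i\,g}-\sqrt{2\delta}\;k\sum_j\|q_{e,j}g\|^2,\\
\|B_eg\|^2&=\sum_i\ip{g}{(\Pi q_e\Pi)_i\,g}+\sum_{i\ne j}\ip{(q_e\Pi)_i\,q_{e,j}g}{(q_e\Pi)_j\,q_{e,i}g}\\
&\le\sum_i\ip{g}{(\Pi q_e\Pi)_i\,g}+2\delta\,k\sum_j\|q_{e,j}g\|^2 .
\end{align*}
Insert these bounds into~\eqref{eq:lin}, multiply by $2p_r(x,y)/r$, and sum over $e$. With these weights, $O_e$ sums to $H[p_r]/r$, which is at most $H$ by Lemma~\ref{lem:smooth}. Similarly $q_e$ sums to $f_r(\Delta)$, which commutes with $\Pi$ and has norm at most $1/r$. The main terms therefore sum to $\sum_i\ip{g}{(f_r(\Delta)\Pi)_i\,g}$. The error is at most $(2\sqrt{2\delta}+2\delta)k^2r^{-1}\|g\|^2$, and $2\sqrt{2\delta}+2\delta\le5\sqrt\delta$ because $\delta\le1$. \qed

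\subsection{Proof of Theorem~\ref{thm:chi}}

Let $T=2t_n$, so that $T=L+O(\ell)$ by Lemma~\ref{lem:one}(c). Choose $\beta=\beta(K)\in(0,1)$ with $100\,\beta^{\tanh(1/(100K))}\le1/200$. We bound $\sum_kZ_k(T)$ over three ranges of $k$.

\paragraph{Case 1: $k\le n^{1/10}$.}
Set $s=L^{-3/4}$, $r=L^{-3}$ and $\gamma=L^{-1/2}$. Let $\Pi$ project onto the eigenvalues of $\Delta$ that are at most $L^{3/4}$. Since $\tanh2>0.96$, Lemma~\ref{lem:one}(a) gives
\[
\Pi(x,x)\le e^{2KL^{3/4}}p_{2K}(x,x)\le n^{-0.9}.
\]
Add $\gamma$ times the inequality of Lemma~\ref{lem:A} to $1-\gamma$ times that of Lemma~\ref{lem:B}. The hypothesis of Lemma~\ref{lem:degree} then holds for all $k$ in this range with
\[
\psi(x)=\gamma f_s(x)+(1-\gamma)f_r(x)\,\mathbf 1\{x\le L^{3/4}\},\qquad
\eta=L^{3/4}n^{-0.9\tanh(s/K)}+5L^3n^{-0.35}.
\]
We have $\eta T\to0$, because $L\tanh(s/K)$ is of order $L^{1/4}$. We split the sum $\sum_{j\ge1}e^{-\psi(\lambda_j)T}$ into three parts.
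\begin{itemize}
\item For $x\le3$, we have $\psi(x)\ge x-\frac92(\gamma s+r)=x-O(L^{-5/4})$. By Lemma~\ref{lem:one}(c), these eigenvalues contribute at most $(v+o(1))/n$.
\item For $3<x\le L^{3/4}$, we have $\psi(x)\ge0.9x$. By Lemma~\ref{lem:one}(b), these contribute at most $e^{-3(0.9T-K\ell)}=o(1/n)$.
\item For $x>L^{3/4}$, we have $\psi(x)\ge\gamma f_s(1/s)=(1-e^{-1})L^{1/4}\ge3$. These contribute at most $ne^{-3T}=o(1/n)$.
\end{itemize}
Lemma~\ref{lem:degree} gives $Z_k(T)\le(v+o(1))^k/k!$, where the $o(1)$ does not depend on $k$. This range contributes at most $e^{v}+o(1)$.

\paragraph{Case 2: $n^{1/10}<k\le\beta n$.}
Apply Lemma~\ref{lem:A} with $s=1/100$. By the choice of $\beta$, the hypothesis of Lemma~\ref{lem:degree} holds with $\psi=f_s$ and $\eta=1/200$. We have $f_s(1)\ge0.995$ and $f_s(3)\ge2.9$. So by Lemma~\ref{lem:one}(b),
\[
e^{\eta T}\sum_{j\ge1}e^{-f_s(\lambda_j)T}\le e^{T/200}\big(L^{3K}e^{-0.995T}+ne^{-2.9T}\big)\le n^{-0.98}.
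\]
Since $\binom nk\le(en^{0.9})^k$, we get $Z_k(T)\le(en^{-0.08})^k$. This range contributes $o(1)$.

\paragraph{Case 3: $k>\beta n$.}
We use two classical facts about the symmetric group. By Young's rule~\citep[Section~2.11]{Sagan}, $\cV_k$ is the sum of the isotypic components whose partitions $(m_1,m_2,\dots)$ have $m_1\ge n-k$. By Frobenius' formula (see~\citep{DSh}), $\sum_e\tau_e$ acts on such a component as the scalar $\sum_im_i(m_i-2i+1)/2$. For every partition, this scalar is at most $n(m_1-1)/2$. Hence $\sum_e(I-\tau_e)\succeq\beta n^2/2$ on $\cV_{\lfloor\beta n\rfloor}^\perp$.

Let $s=K\ell+1$. By Lemma~\ref{lem:one}(b), all entries of $p_s$ are at least $1/(2n)$. Lemma~\ref{lem:smooth} then gives $H\succeq\beta n/(4s)$ on $\cV_{\lfloor\beta n\rfloor}^\perp$. Using~\eqref{eq:I2},
\[
\sum_{k>\beta n}Z_k(T)\le e^{-\beta nT/(8s)}\,\tr e^{-TH/2}=\exp\Big(I_2(T/4)-\frac{\beta nT}{8s}\Big).
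\]
Theorem~\ref{thm:sdpi} and $I_2(0)\le nL$ give $I_2(T/4)\le D+e^{-\ell^2/40}nL\le3nL/\ell^2$. The subtracted term is of order $nL/\ell$. So this range also contributes $o(1)$. \qed

\section{Proofs for the Limit of $\Phi$-Mutual Information}\label{app:main}

Write $t=t_n$ and
\[
a(x,y)=np_t(x,y)-1=n\sum_{j\ge1}e^{-\lambda_jt}\varphi_j(x)\varphi_j(y).
\]
The rows and columns of $a$ sum to zero, and $\frac1n\sum_{x,y}a(x,y)^2=v(t)$. By Lemma~\ref{lem:one}(b,c), $\max|a|\to0$.

\subsection{Proof of Lemma~\ref{lem:F}}

Let $\sigma\sim\pi$, and define $S_1=\sum_xa(x,\sigma(x))$ and $S_2=\sum_xa(x,\sigma(x))^2$. We use Hoeffding's combinatorial central limit theorem~\citep{Hoeffding51}. For an array with zero row and column sums, $S_1$ has variance $\frac1{n-1}\sum a^2$, and it is asymptotically normal provided $\max a^2=o(\frac1n\sum a^2)$. Thus $S_1$ converges in distribution to $\sqrt v\,\xi$.

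The statistic $S_2$ has mean $v(t)$. Apply the same variance formula to the array $a^2$ after centering its rows and columns. This bounds the variance of $S_2$ by $\frac1{n-1}\sum a^4\le2v(t)\max a^2$, which tends to $0$. Since
\[
\log F_t=S_1-\tfrac12S_2+O\big(S_2\max|a|\big),
\]
the convergence in distribution follows.

For the moment bound we use the permanent inequality of Carlen, Lieb and Loss~\citep{CLL}: for nonnegative functions $g_x$,
\[
\E_\pi\prod_xg_x(\sigma(x))\le\prod_x\Big(\frac1n\sum_yg_x(y)^2\Big)^{1/2}.
\]
Take $g_x=(1+a(x,\cdot))^3$. For $|a|\le1$ we have $(1+a)^6\le1+6a+57a^2$, and the rows of $a$ sum to zero. Hence $\E_\pi F_t^3\le e^{57v(t)/2}$. So $F_t^2$ is uniformly integrable, and $\E_\pi F_t^2\to\E\,e^{2\sqrt v\,\xi-v}=e^v$. \qed

\subsection{Proof of Lemma~\ref{lem:cross}}

For $\bj\in\{1,\dots,n-1\}^k$, let $\varphi_\bj=\varphi_{j_1}\otimes\dots\otimes\varphi_{j_k}$ and $\lambda_\bj=\sum_i\lambda_{j_i}$. Let $g_\bj$ equal $\varphi_\bj$ on tuples with distinct entries and zero elsewhere. The positions of any $k$ cards form a Markov chain with generator $-H$. Expanding $F_t=\prod_x(1+a(x,\sigma(x)))$ therefore gives
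\begin{equation}\label{eq:expand}
\E_{\mu_t}F_t=1+\sum_{k=1}^n\frac{n^k}{k!}\sum_\bj e^{-\lambda_\bj t}\,\ip{g_\bj}{e^{-tH}g_\bj}.
\end{equation}
All terms are nonnegative.

Fix $k$, and keep only those $\bj$ with $\lambda_{j_i}\le3$ for every $i$. By Lemma~\ref{lem:one}(b),
\[
1\ge\|g_\bj\|^2\ge1-\sum_{i<i'}\sum_x\varphi_{j_i}(x)^2\varphi_{j_{i'}}(x)^2\ge1-\frac{k^2L^{3K}}n .
\]
The operator $H$ is positive semidefinite, and it preserves both the functions supported on tuples with distinct entries and their orthogonal complement. With~\eqref{eq:upper}, this gives $\ip{g_\bj}{Hg_\bj}\le\ip{\varphi_\bj}{H\varphi_\bj}\le\lambda_\bj$. Jensen's inequality for the spectral measure of $g_\bj$ now gives
\[
\ip{g_\bj}{e^{-tH}g_\bj}\ge\|g_\bj\|^2\exp\big(-t\lambda_\bj/\|g_\bj\|^2\big)=(1-o(1))\,e^{-\lambda_\bj t}.
\]
The error is uniform in $\bj$, because $t\lambda_\bj=O(kL)$. By Lemma~\ref{lem:one}(c), the $k$-th term of~\eqref{eq:expand} is at least $v^k/k!-o(1)$. Fatou's lemma completes the proof. \qed

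\subsection{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:chi} and Lemmas~\ref{lem:F} and~\ref{lem:cross} give
\[
\limsup\E_\pi(h_t-F_t)^2\le e^v-2e^v+e^v=0 .
\]
Combined with Lemma~\ref{lem:F}, this shows that $h_t$ converges in distribution to $Y=e^{\sqrt v\,\xi-v/2}$ and that $h_t^2$ is uniformly integrable. The function $\Phi$ is continuous and satisfies $|\Phi(r)|\le C(1+r^2)$, so $\E_\pi\Phi(h_t)\to\E\,\Phi(Y)$. Finally, $\frac12\E|Y-1|$ is the total variation distance between $\mathcal N(0,1)$ and $\mathcal N(\sqrt v,1)$, which equals $\erf(\sqrt{v/8})$. Also $\E[Y\log Y]=v/2$ and $\E\,Y^2=e^v$. \qed

\subsection{Proof of Corollary~\ref{cor:cutoff}}

The estimate for $t_*$ is Lemma~\ref{lem:one}(c). Choose constants $v_-<v_+$ with $\erf(\sqrt{v_-/8})<\epsilon<\erf(\sqrt{v_+/8})$. By Theorem~\ref{thm:main} and the monotonicity of $d$, for large $n$ the time $\tmix(\epsilon)$ lies between the times at which $v(t)=v_+$ and $v(t)=v_-$. Since $v(t+s)\le e^{-2\lambda s}v(t)$, these times are within $|\log v_\pm|/(2\lambda)$ of $t_*$. \qed

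\subsection{Proof of Corollary~\ref{cor:grids}}

On a cycle or path with $m$ vertices, the trigonometric eigenvectors satisfy $\varphi_j(x)^2\le2/m$. The eigenvalues satisfy $\lambda_j\ge c_0j^2\lambda$ for an absolute constant $c_0>0$. So $mp_{1/\lambda}(x,x)$ is bounded by an absolute constant. By the two facts stated after Assumption~\ref{ass}, all tori and grids satisfy that assumption with an absolute constant $K$.

In each case the eigenvalue $\lambda$ has multiplicity $M$, and every larger eigenvalue is at least $2\lambda$. At time $(\log(Mn)+u)/(2\lambda)$, the eigenvalue $\lambda$ contributes exactly $e^{-u}$ to $v$. The larger eigenvalues contribute $o(1)$, by Lemma~\ref{lem:one}(b) with $b=2$. Theorem~\ref{thm:main} gives the claim. The hypercube is the grid with $m=2$, for which $\lambda=2$. \qed

\end{document}
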